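\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Log}{\operatorname{Log}}

\begin{document}

\title[A short proof for norms of Gaussian matrices]{A short proof of two-sided bounds for $\ell_p\to\ell_q$ norms of Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short self-contained proof of the theorem of Lata{\l}a and Strzelecka on the expected $\ell_p\to\ell_q$ norm of a matrix with independent centered Gaussian entries, $1\le p\le 2\le q\le\infty$. The proof rests on one application of the Sudakov--Fernique inequality and treats all exponents, including $p=q=2$, in the same way. It shows that the expected operator norm is comparable, with absolute constants, to the expected largest $\ell_{p^*}$ norm of a row plus the expected largest $\ell_q$ norm of a column.
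\end{abstract}

\maketitle

\section{Introduction}

Fix exponents $1\le p\le 2\le q\le\infty$ and a real matrix $A=(a_{ij})_{i\le m,j\le n}$, and put $G_A=(a_{ij}g_{ij})_{i\le m,j\le n}$. Here and below, $g$, $g_i$, and $g_{ij}$ are independent standard Gaussian variables. We are interested in the expectation of
\[
\|G_A\|_{p\to q}=\sup_{s\in B_{q^*}^m,\ t\in B_p^n}\ \sum_{i,j}a_{ij}g_{ij}s_it_j,
\]
where $B_p^n$ is the unit ball of $\ell_p^n$ and a star marks the conjugate exponent.

The symbols $\lesssim$ and $\sim$ stand for one-sided and two-sided inequalities up to absolute constants; a subscript lists parameters on which the constants may depend. We set $\Log x=1\vee\ln x$ for $x>0$ and $\Log 0=1$. The rows and columns enter the estimates through
\begin{align*}
D_1&=\max_i\|(a_{ij})_j\|_{p^*}, & M_1&=\E\max_i\|(a_{ij}g_{ij})_j\|_{p^*},\\
D_2&=\max_j\|(a_{ij})_i\|_{q}, & M_2&=\E\max_j\|(a_{ij}g_{ij})_i\|_{q}.
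\end{align*}

For constant $A$ the order of $\E\|G_A\|_{p\to q}$ is given by Chevet's inequality \cite{Ch}. For arbitrary $A$ and $p=q=2$ it was found by Lata{\l}a, van Handel, and Youssef \cite{LvHY} by the moment method, following \cite{BvH,vH}. Gu\'edon, Hinrichs, Litvak, and Prochno \cite{GHLP} conjectured the answer for $p\le2\le q$, and estimates with logarithmic losses were obtained in \cite{GHLP,APSS}. The conjecture was settled by Lata{\l}a and Strzelecka \cite[Theorem~2]{LS} in the following form.

\begin{thm}\label{thm:main}
Let $p^*,q\in[2,\infty)$. Then, for all $m$, $n$, and $A$,
\begin{align*}
\E\|G_A\|_{p\to q}
&\sim_{p,q} D_1+D_2+\E\max_{i,j}|a_{ij}g_{ij}|\\
&\sim D_1+D_2+\max_{k\ge0}\inf_{|I|=k}\sqrt{\Log k}\max_{(i,j)\notin I}|a_{ij}|\\
&\sim_{p,q} D_1+D_2+\max_{k\ge0}\inf_{|I|=|J|=k}\sqrt{\Log k}\max_{i\notin I,\,j\notin J}|a_{ij}|\\
&\sim_{p,q} M_1+M_2.
\end{align*}
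\end{thm}

In these formulas $k$ runs over the values for which the sets exist, and a maximum over the empty set is zero.

The proof in \cite{LS} starts from a bound with a power of $\Log(mn)$, lowers that power by studying connected subsets of a graph associated with $A$, and removes the dimension by block decompositions. Exponents close to $2$ need a separate argument. Bednorz, Martynek, and Meller \cite{BMM} recently proposed a different route, which they present as a candidate proof. It combines four chaining hierarchies with a contraction principle for $\gamma_2$ and a lower bound for exponential processes. Pellegrino and Teixeira \cite{PT} treat the other ranges of $p$ and $q$, and rely on \cite{LS} in the range considered here. For Euclidean norms of tensors, see \cite{DW,LL}.

Our aim is to give a direct proof of Theorem~\ref{thm:main}. It needs no chaining, moment computations, or decompositions of the matrix, and it does not assume the case $p=q=2$. We obtain the theorem from the following more precise statement.

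\begin{thm}\label{thm:abs}
For all $1\le p\le 2\le q\le\infty$ and all $m$, $n$, and $A$,
\[
\tfrac12(M_1+M_2)\le \E\|G_A\|_{p\to q}\le 300\,(M_1+M_2).
\]
\end{thm}

\subsection{Consequences of the main result}

The upper bound in the first line of Theorem~\ref{thm:main} was proved in \cite{LS} with a constant of order at most $(p^*\vee q)^{13/2}$. Theorem~\ref{thm:abs} gives $(p^*\vee q)^{1/2}$. More precisely, it gives the estimate stated as Conjecture~5 in \cite{LS}, which is the target of \cite{BMM}.

\begin{cor}\label{cor:sharp}
For all $1\le p\le 2\le q\le\infty$ and all $m$, $n$, and $A$,
\[
\E\|G_A\|_{p\to q}\lesssim \sqrt{p^*\wedge\Log n}\,D_1+\sqrt{q\wedge\Log m}\,D_2+\E\max_{i,j}|a_{ij}g_{ij}|.
\]
\end{cor}

\begin{rmk}
By conditioning, Theorem~\ref{thm:abs} also holds when $A$ is random and independent of $(g_{ij})$. In particular, it holds with the same constants for matrices whose entries are independent Gaussian mixtures.
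\end{rmk}

\subsection{Strategy of the proof of the main result}

The whole difficulty lies in the next proposition, in which one Gaussian vector is shared by all the rows and one by all the columns.

\begin{prop}\label{prop:key}
If $p^*,q\in[2,\infty)$, then
\[
\E\|G_A\|_{p\to q}\le 16\sqrt{10}\,\Bigl(3D_1+3D_2+\E\max_i\|(a_{ij}g_j)_j\|_{p^*}+\E\max_j\|(a_{ij}g_i)_i\|_q\Bigr).
\]
\end{prop}

Maxima of this form appear in \cite{vH} for $p=q=2$. They also control the chaining in \cite{BMM}, so the argument proposed there would give the same inequality with an unspecified absolute constant. Our contribution is the proof.

We start from an idea of van Handel \cite[Section~4]{vH}. Put
\begin{equation}\label{eq:rc}
r_i(t)=\Bigl(\sum_j a_{ij}^2t_j^2\Bigr)^{1/2},\qquad c_j(s)=\Bigl(\sum_i a_{ij}^2s_i^2\Bigr)^{1/2}.
\end{equation}
In our setting, his idea is to compare $\sum_{i,j}a_{ij}g_{ij}s_it_j$ with the sum of the process $\sum_i s_ir_i(t)g_i$ and an independent column analogue. These two processes have suprema of the right size, but their increments may be too small: a change of $s_i$ can be offset by a change of $r_i(t)$. In \cite{vH} this is repaired by adding a correction term, which in general is too large.

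We repair it differently. After a standard rounding, all coordinates of $s$ and $t$ are signed powers of $4$. We give the $i$th row a whole sequence $(h_{i,k})_{k\in\Z}$ of independent Gaussian variables, and use the one whose label $k$ records the dyadic scale of $r_i(t)/|s_i|^{q^*-1}$. The label and the product $s_ir_i(t)$ together determine $s_i$, so every change of $s_i$ is now seen by the process. The freedom to choose a label costs little, because the labels are bounded on average.

\subsection{Organization of the paper}

Section~\ref{sec:deduction} derives Theorems~\ref{thm:main} and~\ref{thm:abs} and Corollary~\ref{cor:sharp} from Proposition~\ref{prop:key}. The proposition is proved in Section~\ref{sec:comparison}, which can be read on its own.

\section{Proof of Theorem~\ref{thm:main} and its refinements}\label{sec:deduction}

The arguments of this section are standard (cf.\ \cite[Section~2]{vH} and \cite[Section~5.4]{APSS}), and we include them for completeness. Write
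\[
V_j=\|(a_{ij}g_{ij})_i\|_q,\qquad M_\infty=\E\max_{i,j}|a_{ij}g_{ij}|.
\]
Jensen's inequality gives $\E V_j\ge\E|g|\,\|(a_{ij})_i\|_q$, and likewise for the rows. Hence
\begin{equation}\label{eq:lower}
D_1\le\sqrt{\pi/2}\,M_1,\qquad D_2\le\sqrt{\pi/2}\,M_2,\qquad M_\infty\le M_1\wedge M_2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
The operator norm dominates the $\ell_{p^*}$ norm of each row and the $\ell_q$ norm of each column, which gives the lower bound. Moreover, $\E\|G_A\|_{p\to q}$ equals $M_2$ if $p=1$ and $M_1$ if $q=\infty$. We may therefore assume that $p^*,q<\infty$.

The variable $U_j=\|(a_{ij}g_i)_i\|_q$ has the same law as $V_j$, and the $V_j$ are independent. For $u\ge0$ and $\theta=\sum_j\Prob(V_j>u)$ we thus have
\[
\Prob\bigl(\max_jU_j>u\bigr)\le 1\wedge\theta\le 2(1-e^{-\theta})\le 2\,\Prob\bigl(\max_jV_j>u\bigr).
\]
Integration gives $\E\max_jU_j\le 2M_2$, and similarly $\E\max_i\|(a_{ij}g_j)_j\|_{p^*}\le2M_1$. Now apply Proposition~\ref{prop:key} and \eqref{eq:lower}, noting that $16\sqrt{10}\,(3\sqrt{\pi/2}+2)<300$.
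\end{proof}

To evaluate $M_1$ and $M_2$ we use a classical estimate for maxima (see \cite[Lemmas~2.3 and~2.4]{vH}).

\begin{lem}\label{lem:max}
Let $\sigma_1\ge\dots\ge\sigma_N\ge0$ and $\Gamma=\max_l\sigma_l\sqrt{\ln(l+1)}$. Then $\E\max_l\sigma_l|g_l|\sim\Gamma$. Moreover, $\E\max_l\xi_l\lesssim\Gamma$ for any random variables satisfying $\Prob(\xi_l>u\sigma_l)\le2e^{-u^2/2}$ for all $u\ge0$ and $l\le N$.
\end{lem}

\begin{proof}
For $u\ge2$ we have $\Prob(\max_l\xi_l>u\Gamma)\le2\sum_l(l+1)^{-u^2/2}\le 8\cdot2^{-u^2/2}$. Integrating in $u$ proves the second claim, and with it the upper bound in the first. The lower bound holds because $\E\max_{i\le l}|g_i|\sim\sqrt{\ln(l+1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Since $q\ge2$, the variable $V_j$ is a $\sigma_j$-Lipschitz function of $(g_{ij})_i$, where $\sigma_j=\max_i|a_{ij}|$. Gaussian concentration \cite[Theorem~5.6]{BLM} therefore gives $\Prob(V_j-\E V_j>u\sigma_j)\le e^{-u^2/2}$ for $u\ge0$. After ordering the columns so that $(\sigma_j)$ is nonincreasing, Lemma~\ref{lem:max} yields
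\[
\E\max_j(V_j-\E V_j)\lesssim\E\max_j\sigma_j|g_j|\le M_\infty.
\]
The last step holds because the $\sigma_j$ are moduli of entries in distinct positions. Next, $\E V_j\le D_2\,\E\max_i|g_{ij}|\lesssim\sqrt{\Log m}\,D_2$, and for finite $q$ also $\E V_j\le(\E V_j^q)^{1/q}\le\sqrt q\,D_2$. The rows are handled in the same way, so
\begin{equation}\label{eq:upper}
M_1\lesssim\sqrt{p^*\wedge\Log n}\,D_1+M_\infty,\qquad M_2\lesssim\sqrt{q\wedge\Log m}\,D_2+M_\infty.
\end{equation}
It remains to apply Theorem~\ref{thm:abs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:abs}, \eqref{eq:lower}, and \eqref{eq:upper} show that
\[
\E\|G_A\|_{p\to q}\sim M_1+M_2\sim_{p,q}D_1+D_2+M_\infty.
\]
Denote by $D_\infty$ and $D_\infty'$ the last summands in the second and third lines of the theorem. Let $(a_k^*)_{k\ge1}$ be the nonincreasing rearrangement of the numbers $|a_{ij}|$, extended by zeros. Then $D_\infty=\max_{k\ge0}\sqrt{\Log k}\,a_{k+1}^*$, so $D_\infty\sim M_\infty$ by Lemma~\ref{lem:max}. Any $k\le m\wedge n$ entries can be covered by $k$ rows, whence $D_\infty'\le D_\infty$. It is now enough to show that
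\begin{equation}\label{eq:count}
\sqrt{\Log k}\,a_{k+1}^*\lesssim\sqrt{p^*}D_1+\sqrt q\,D_2+D_\infty'\qquad\text{for all }k\ge0.
\end{equation}

We count entries as in \cite[Section~2]{LS}. For $k\le1$, \eqref{eq:count} follows from $a_1^*\le D_1$. For $k\ge2$ put $l=\lfloor\sqrt{k/2}\rfloor$. By the definition of $D_\infty'$, there are at most $l$ rows and at most $l$ columns outside of which all entries have modulus at most $D_\infty'/\sqrt{\Log l}$. (If $l\ge m\wedge n$, take all rows or all columns.) A row has at most $l$ entries of modulus greater than $l^{-1/p^*}D_1$, and a column has at most $l$ entries of modulus greater than $l^{-1/q}D_2$. As $2l^2\le k$, we get
\[
a_{k+1}^*\le\max\bigl\{l^{-1/p^*}D_1,\ l^{-1/q}D_2,\ D_\infty'/\sqrt{\Log l}\bigr\}.
\]
This implies \eqref{eq:count}, since $\Log k\lesssim\Log l\le\rho\, l^{2/\rho}$ for every $\rho\ge2$.
\end{proof}

\section{The Gaussian comparison}\label{sec:comparison}

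In this section we prove Proposition~\ref{prop:key}. The only external tool is the Sudakov--Fernique inequality \cite[Theorem~13.3]{BLM}: if two centered Gaussian processes on a countable set satisfy $\E(X_\tau-X_{\tau'})^2\le\E(W_\tau-W_{\tau'})^2$ for all $\tau,\tau'$, then $\E\sup_\tau X_\tau\le\E\sup_\tau W_\tau$. (The countable case follows from the finite one by monotone convergence.)

We may assume that $A\neq0$ and, after deleting them, that $A$ has no zero rows or columns. Let
\[
\Lambda=\{\pm4^k\colon k\in\Z\},\qquad S=B_{q^*}^m\cap\Lambda^m,\qquad T=B_p^n\cap\Lambda^n.
\]
For $(s,t)\in S\times T$ the numbers $r_i(t)$ and $c_j(s)$ from \eqref{eq:rc} are positive, so we can define
\[
v_i(s,t)=\frac{r_i(t)}{D_2|s_i|^{q^*-1}},\qquad w_j(s,t)=\frac{c_j(s)}{D_1|t_j|^{p-1}},
\]
and the labels $k_i(s,t)=\lfloor\log_2v_i(s,t)\rfloor$ and $l_j(s,t)=\lfloor\log_2w_j(s,t)\rfloor$. Let $h_{i,k}$ and $\tilde h_{j,l}$, where $i\le m$, $j\le n$, and $k,l\in\Z$, be independent standard Gaussian variables. We consider three centered Gaussian processes on $S\times T$:
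\begin{gather*}
X_{s,t}=\sum_{i,j}a_{ij}g_{ij}s_it_j,\\
Y_{s,t}=\sum_i s_ir_i(t)\,h_{i,k_i(s,t)},\qquad Z_{s,t}=\sum_j t_jc_j(s)\,\tilde h_{j,l_j(s,t)}.
\end{gather*}
Replacing $(A,p,q)$ by $(A^T,q^*,p^*)$ interchanges $Y$ and $Z$. Thus it suffices to prove the next two lemmas for $Y$.

\begin{lem}\label{lem:incr}
For all $(s,t),(s',t')\in S\times T$,
\begin{align*}
5\,\E(Y_{s,t}-Y_{s',t'})^2&\ge\sum_{(i,j)\colon s_i\ne s_i'}a_{ij}^2\bigl((s_it_j)^2+(s_i't_j')^2\bigr),\\
5\,\E(Z_{s,t}-Z_{s',t'})^2&\ge\sum_{(i,j)\colon t_j\ne t_j'}a_{ij}^2\bigl((s_it_j)^2+(s_i't_j')^2\bigr).
\end{align*}
\end{lem}

\begin{proof}
Fix $i$ with $s_i\ne s_i'$, and put $x=s_ir_i(t)$, $y=s_i'r_i(t')$, $k=k_i(s,t)$, and $k'=k_i(s',t')$. Different rows contribute independent terms to $Y$, and
\[
x^2+y^2=\sum_ja_{ij}^2\bigl((s_it_j)^2+(s_i't_j')^2\bigr).
\]
So we only need to check that
\[
5\,\E(xh_{i,k}-yh_{i,k'})^2\ge x^2+y^2.
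\]
If $k\ne k'$ or $xy<0$, the expectation alone is at least $x^2+y^2$. Otherwise it equals $(x-y)^2$, and $s_i,s_i'$ are distinct elements of $\Lambda$ of the same sign. By symmetry we may assume that $s_i/s_i'\ge4$. Since the labels agree,
\[
\frac xy=\Bigl(\frac{s_i}{s_i'}\Bigr)^{q^*}\frac{v_i(s,t)}{v_i(s',t')}\ge4\cdot\frac12=2.
\]
Therefore $5(x-y)^2-(x^2+y^2)=2(2x-y)(x-2y)\ge0$.
\end{proof}

\begin{lem}\label{lem:sup}
We have
\begin{align*}
\E\sup_{S\times T}Y_{s,t}&\le3D_2+\E\max_j\|(a_{ij}g_i)_i\|_q,\\
\E\sup_{S\times T}Z_{s,t}&\le3D_1+\E\max_i\|(a_{ij}g_j)_j\|_{p^*}.
\end{align*}
\end{lem}

\begin{proof}
Since $T\subset B_2^n$, the triangle inequality in $\ell_{q/2}$ gives, for $t\in T$ and $b\in\R^m$,
\begin{equation}\label{eq:convex}
\|(b_ir_i(t))_i\|_q=\Bigl\|\sum_jt_j^2\,(a_{ij}^2b_i^2)_i\Bigr\|_{q/2}^{1/2}\le\max_j\|(a_{ij}b_i)_i\|_q.
\end{equation}
In particular, $\|(r_i(t))_i\|_q\le D_2$.

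Let $\eta_i=\sup_{k\in\Z}(|h_{i,k}|-|k|)\ge0$. For $u,z\ge0$, a shift in the Gaussian integral shows that $\Prob(|g|>u+z)\le e^{-z^2/2}\,\Prob(|g|>u)$. Hence, by the union bound,
\[
\Prob(\eta_i>1+u)\le\Prob(|g|>u)\sum_{k\in\Z}e^{-(1+|k|)^2/2}\le\Prob(|g|>u).
\]
The $\eta_i$ are independent, so they can be coupled with $(g_i)$ in such a way that $\eta_i\le1+|g_i|$ for all $i$. Consequently,
\begin{equation}\label{eq:eta}
\E\max_j\|(a_{ij}\eta_i)_i\|_q\le D_2+\E\max_j\|(a_{ij}g_i)_i\|_q.
\end{equation}

Now fix $(s,t)\in S\times T$ and abbreviate $r_i=r_i(t)$, $v_i=v_i(s,t)$, $k_i=k_i(s,t)$. Then
\begin{equation}\label{eq:split}
Y_{s,t}\le\sum_i|s_i|r_i\eta_i+\sum_i|s_i|r_i|k_i|.
\end{equation}
By H\"older's inequality and \eqref{eq:convex}, the first sum is at most $\max_j\|(a_{ij}\eta_i)_i\|_q$. To bound the second, note that $v_i|k_i|\le1+v_i^q$. Indeed, if $v_i\ge1$, then $0\le k_i\le v_i$, so $v_i|k_i|\le v_i^2\le v_i^q$. If $v_i<1$, then $v_i|k_i|\le2^{1-|k_i|}|k_i|\le1$. Using $(q^*-1)q=q^*$, we obtain
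\[
\sum_i|s_i|r_i|k_i|=D_2\sum_i|s_i|^{q^*}v_i|k_i|\le D_2\sum_i\Bigl(|s_i|^{q^*}+\frac{r_i^q}{D_2^q}\Bigr)\le2D_2.
\]
Both bounds are independent of $(s,t)$, so \eqref{eq:split} and \eqref{eq:eta} give the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $y\in\R^m$, and let $s\in B_{q^*}^m$ have nonzero coordinates. Round each $|s_i|$ down to a power of $4$ and give it the sign of $y_i$ (either sign if $y_i=0$). The resulting vector $\hat s$ lies in $S$, and $\langle s,y\rangle\le4\langle\hat s,y\rangle$. Such vectors $s$ are dense in $B_{q^*}^m$, so $\|y\|_q\le4\sup_{s\in S}\langle s,y\rangle$. The same argument applies to $T$ and the $\ell_{p^*}$ norm. Thus
\[
\|G_A\|_{p\to q}\le4\sup_{s\in S}\|G_A^Ts\|_{p^*}\le16\sup_{S\times T}X_{s,t}.
\]

The difference $s_it_j-s_i't_j'$ vanishes unless $s_i\ne s_i'$ or $t_j\ne t_j'$, and its square never exceeds $2((s_it_j)^2+(s_i't_j')^2)$. Hence Lemma~\ref{lem:incr} gives
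\begin{align*}
\E(X_{s,t}-X_{s',t'})^2&=\sum_{i,j}a_{ij}^2(s_it_j-s_i't_j')^2\\
&\le10\,\E(Y_{s,t}-Y_{s',t'})^2+10\,\E(Z_{s,t}-Z_{s',t'})^2.
\end{align*}
Since $Y$ and $Z$ are independent, the Sudakov--Fernique inequality applies with $W=\sqrt{10}\,(Y+Z)$. It yields
\[
\E\|G_A\|_{p\to q}\le16\sqrt{10}\,\Bigl(\E\sup_{S\times T}Y_{s,t}+\E\sup_{S\times T}Z_{s,t}\Bigr),
\]
and Lemma~\ref{lem:sup} completes the proof.
\end{proof}

\end{document}
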